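\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}

\def\reals{{\mathbb R}}
\def\ints{{\mathbb Z}}
\def\eps{{\varepsilon}}
\def\bd{{\partial}}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\K{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Covering Caps in Any Dimension with Applications to Nearest-Neighbor Searching with Points and Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An extreme-point query asks for the point of a given $n$-point set in $\reals^d$ that minimizes a linear function. Since the 1980s, answering such queries very fast has taken about $n^{\lfloor d/2\rfloor}$ storage, the worst-case size of a convex hull. We show that, for points and queries with polynomially bounded integer coordinates, the exponent can be lowered to $k=\lfloor (d+1)/3\rfloor$: (i) For every $\eps>0$ there is a data structure with $O(n^{k+\eps})$ storage and preprocessing time and $O(n^\eps)$ query time. (ii) The exponent $k$ is optimal among all structures that certify their answers by stored polyhedra of constant complexity, a class that includes ours. The upper bound rests on a new theorem about covering the caps of a point set.

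For the same kind of input, we obtain exact nearest-neighbor searching in $\reals^d$ with storage exponent $\lfloor (d+2)/3\rfloor$ instead of $\lceil d/2\rceil$. We also find the point nearest to a query line in $\reals^3$ in $O(n^\eps)$ time using $O(n^{3+\eps})$ storage, the size asked for by Agarwal, Ezra, and Sharir.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in $\reals^d$, for a fixed $d\ge2$. An \emph{extreme-point query} specifies a linear function $f$ and asks for a point of $P$ at which $f$ is smallest. Such a query decides whether a halfspace is empty. After linearization~\cite{AM}, it also finds the nearest point of $P$ under any distance whose square is a polynomial of bounded degree in the data point. We study the storage needed to answer these queries in $O^*(1)$ time. Here $O^*(\cdot)$ suppresses a factor $n^\eps$, for an arbitrarily small fixed $\eps>0$, and a constant depending on $d$ and $\eps$.

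The standard approach decomposes the space of queries into simple cells, usually in a hierarchy built from random samples, and locates the query in one cell per level. Its storage is therefore governed by the size of a convex hull, which can be $\Theta(n^{\lfloor d/2\rfloor})$. A query algorithm has more freedom than this: it may split the nearly optimal points into a few groups and search each group separately. On the moment curve, where the hull is largest, this is very effective, because a supporting hyperplane touches the curve in at most $d/2$ places and each of them can be found by a one-dimensional search. We determine how much this freedom is worth in the worst case.

\paragraph{Related work.}
Clarkson~\cite{Cl} obtained $O(\log n)$ query time with $O^*(n^{\lceil d/2\rceil})$ storage for nearest-neighbor searching in $\reals^d$; the corresponding bound for extreme points is $O^*(n^{\lfloor d/2\rfloor})$. Later work~\cite{Ma,MS} removed subpolynomial factors and gave trade-offs, but kept these exponents. To our knowledge, nothing better has been published for integer coordinates bounded by an arbitrary fixed power of $n$. Erickson~\cite{Er} proved lower bounds for halfspace emptiness, in a model based on polyhedral covers, with a storage exponent of roughly $\sqrt{2d}$. Approximate queries with relative error $\xi$ can be handled with $O(\xi^{-(d-1)/2})$ storage~\cite{AHV,AFM}, which is far too large at the accuracy needed for exact answers.

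Agarwal, Ezra, and Sharir~\cite{AES} used vertical decompositions to study proximity problems for points and lines in $\reals^3$; see~\cite{AES26,AKS} for later work in this direction. They find the point nearest to a query line in $O^*(1)$ time with $O^*(n^4)$ storage. They ask whether their structures are nearly optimal and, in particular, whether $O^*(n^3)$ storage suffices for this problem, with logarithmic query time.

\paragraph{Our contributions.}
Throughout the paper we put
\[
k=\left\lfloor \frac{d+1}{3}\right\rfloor ,
\]
so $k$ is the least integer with $d+1\le 3k+2$. It is smaller than $\lfloor d/2\rfloor$ for $d=4$ and for every $d\ge6$.

\smallskip\noindent\textbf{\textit{Covering caps.}}
The \emph{$\delta$-cap} of a linear function $f$ is the set of points $p\in P$ with $f(p)\le\min_P f+\delta$. For $P\subset[-1,1]^d$ we construct a family $\A$ of subsets of $P$ with $\sum_{A\in\A}|A|^k\le\delta^{-\eps}n^k$, such that the $\delta$-cap of any $f$ with $|\nabla f|\le 1$ is covered by at most $\delta^{-\eps}$ sets of $\A$, all contained in its $O(\delta)$-cap (Section~\ref{sec:cover}).

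\smallskip\noindent\textbf{\textit{Data structures.}}
For arbitrary real points, extreme-point queries can be answered with relative error $\xi$ in $O(\xi^{-\eps})$ time, using $O(n^k\xi^{-\eps})$ storage and preprocessing time (Section~\ref{sec:ds}). When the coordinates of the points and queries are integers bounded by $n^{O(1)}$, this gives \emph{exact} answers in $O^*(1)$ time, with the following storage bounds.
\begin{center}
\begin{tabular}{l|c|c}
Query & Previous storage & New storage\\ \hline
Extreme point, halfspace emptiness in $\reals^d$ & $O^*(n^{\lfloor d/2\rfloor})$ & $O^*(n^{\lfloor (d+1)/3\rfloor})$\\
Nearest or farthest neighbor in $\reals^d$ & $O^*(n^{\lceil d/2\rceil})$ & $O^*(n^{\lfloor (d+2)/3\rfloor})$\\
Nearest point to a line in $\reals^3$ & $O^*(n^4)$ & $O^*(n^3)$
\end{tabular}
\end{center}
The previous bounds hold for arbitrary real input, and the first two come with logarithmic query time. We do not obtain either of these features.

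\smallskip\noindent\textbf{\textit{Lower bound.}}
Any structure that certifies each answer by at most $Q$ stored polyhedra of constant complexity needs $\Omega(n^k/Q^{k^2})$ storage, even for polynomially bounded integer input (Section~\ref{sec:lower}). Our structure is of this kind, so in this model the exponent $k$ is exact in every dimension.

\smallskip\noindent\textbf{\textit{Why one third.}}
A hyperplane tangent to a curve at a given point satisfies two linear conditions, which explains the exponent $d/2$. But isolated contacts can be searched separately. The contacts that resist such splitting are spread out, and we show that if they vary from query to query, then the data behave like a surface, so that each contact point imposes \emph{three} conditions. Hence $k$ random contact points essentially determine the face that is touched. Section~\ref{sec:exact} proves this in an idealized setting, and Section~\ref{sec:enclose} transfers it to finite precision by compactness and an entropy argument.

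Several ingredients have precedents. The count of three conditions per point is familiar from Terracini's lemma and weakly defective varieties~\cite{CC}. Our non-concentration condition is of the kind studied in~\cite{KLW}, and enforcing it by maximizing over convex sets resembles the treatment of convex Frostman conditions in~\cite{WZ}. Summing entropy over successive magnifications follows the spirit of~\cite{HS}, and hierarchies of affinely normalized caps appear in~\cite{AFM}. The lower bound extends Erickson's device of squaring a linear equation~\cite{Er}.

\section{Determining a Face from a Few Points}
\label{sec:exact}

Let $V$ be a Euclidean space and fix $\alpha>0$. In this section point sets are replaced by Borel measures, and near contacts by exact ones.

A probability measure $\lambda$ on the unit sphere of $V$ is \emph{diffuse} if, for every $h\in V^*$ that does not vanish identically on $\supp\lambda$,
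\[
\lambda\{|h|\le u\}=O(u^\alpha)\qquad\text{as } u\to0 .
\]
The constant may depend on $h$ and $\lambda$. A \emph{contact system} is a probability distribution on a set of pairs $(g,\lambda)$, its \emph{members}, where $g$ ranges over a bounded subset of $V^*$ and $\lambda$ is diffuse, such that any two members $(g,\lambda)$, $(g',\lambda')$, distinct or not, satisfy:
\begin{itemize}
\item[(C1)] $g'\ge0$ on $\supp\lambda$;
\item[(C2)] $g'$ vanishes identically on $\supp\lambda$ if and only if $g'=g$.
\end{itemize}
Thus $g$ is a supporting hyperplane and $\lambda$ is a distribution on points that it touches. To draw a \emph{$t$-sample}, we draw a member and then independent points $p_1,\ldots,p_t$ from $\lambda$. Our goal is to show that, if $\dim V\le3t+2$, a $t$-sample determines $g$ up to countably many choices.

Conditioning on $p_1=o$ yields another contact system. We split it into countably many \emph{pieces}. For $j=0,1,\ldots,\dim V$ in turn, consider the $j$-dimensional subspaces $L\subseteq V^*$ that contain $g$ with positive probability among the members not yet removed. There are countably many, since any two of them meet in a null set. For each such $L$, remove the members with $g\in L$, and call them, with the normalized distribution, the piece of $L$. In this piece, $g$ lies in any given proper subspace of $L$ with probability zero. By (C2), $g$ is constant on a piece with $\dim L\le1$.

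\begin{lemma}\label{lem:three}
For almost every $o$, every piece with $\dim L\ge2$ has $\dim L\le\dim V-3$.
\end{lemma}

\noindent{\bf Proof.}
Let $\K$ be the closed convex cone spanned by the supports of all members, and let $\nu_p$ be the conditional law of $g$ given $p_1=p$. After discarding a null set of points $p$, every functional in $\supp\nu_p$ vanishes at $p$ and is nonnegative on $\K$. For each open ball $D$ in a countable base of $V^*$, put $Z_D=\{p\mid \nu_p(D)>0\}$.

\smallskip\noindent\textit{Choice of $o$.}
By the Besicovitch differentiation theorem~\cite[Chapter 2]{Mat}, for every $\lambda$, $\lambda$-almost every point of $Z_D$ is a $\lambda$-density point of $Z_D$. Next, writing $B(o,r)$ for a closed ball,
\[
\int\frac{\lambda(B(o,2r))}{\lambda(B(o,r))}\,d\lambda(o)
=\int\!\!\int_{B(p,2r)}\frac{d\lambda(o)}{\lambda(B(o,r))}\,d\lambda(p)=O(1),
\]
because $B(p,2r)$ is a union of $O(1)$ sets of diameter at most $r$, each contributing at most $1$ to the inner integral. Put $m_j=\lambda(B(o,2^{1-j}))$, so $m_0=1$. By the theorems of Fubini and Fatou, almost every $o$ has the following properties, in the system conditioned on $p_1=o$.
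\begin{itemize}
\item[(a)] For almost every member, $o\in\supp\lambda$, and $o$ is a $\lambda$-density point of every $Z_D$ containing it.
\item[(b)] For infinitely many $N$, the expectation of $\sum_{j<N}m_j/m_{j+1}$ is at most $C_0N$, where $C_0=C_0(o)$.
\end{itemize}
Fix such an $o$ and suppose, for a contradiction, that some piece has $\dim L\ge2$ and $\dim L^\perp\le2$, where $L^\perp\subseteq V$ is the common kernel of $L$. From now on all members and probabilities refer to this piece, from which we delete a null set so that (a) holds and $g\in\supp\nu_o$ for every member. Constants $c_i$, $C_i$ may depend on $o$, on the piece, and on $\alpha$, but not on the member or on the parameters $\theta$ and $N$ below.

\smallskip\noindent\textit{A basic inequality.}
Choose functionals of members that form a basis of $L$, and let $\psi$ be their sum. Since the basis has at least two elements, (C1) and (C2) imply that $\psi$ does not vanish identically on the support of any member.

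Note that $o\in L^\perp$. We represent each point near $o$ by its multiple on the hyperplane $\langle\cdot,o\rangle=1$, and write it as
\[
p=o+x(p)\,e+w(p).
\]
Here $e$ is a unit vector of $L^\perp$ orthogonal to $o$, and $w(p)$ is orthogonal to $L^\perp$. If $\dim L^\perp=1$, we put $e=0$ and $x\equiv0$. The basis functionals are nonnegative on $\K$, so $\psi(p)$ and $|w(p)|$ are within a constant factor of each other for $p\in\K$.

Let $\theta>0$ be small. Cover the compact set $\supp\nu_o$ by finitely many base balls $D$ of diameter at most $\theta$ that meet it, and let $Z$ be the intersection of the corresponding sets $Z_D$. By (a), $o$ is a density point of $Z$ for every member. For $p\in Z$ and $g\in\supp\nu_o$ there is a functional $\tilde g$, within distance $\theta$ of $g$, that vanishes at $p$ and is nonnegative on $\K$. Since $\tilde g(p-\bar p)\le0$ for $\bar p\in\K$, we get
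\begin{equation}\label{eq:basic}
g(p)-g(\bar p)\le\theta\,|p-\bar p|\qquad (p\in Z,\ \bar p\in\K,\ g\in\supp\nu_o).
\end{equation}
Taking $\bar p=o$ and summing over the basis gives $|w(p)|=O(\theta|p-o|)$. For small $\theta$ we therefore have
\begin{equation}\label{eq:flat}
|w(p)|\le|x(p)|\qquad\text{for all $p\in Z$ near $o$.}
\end{equation}

\smallskip\noindent\textit{Points at many scales.}
Let $N$ be as in (b). By Markov's inequality, at least half of the members satisfy $\sum_{j<N}m_j/m_{j+1}\le C_1N$. Consider such a member, and assume that $N$ is sufficiently large in terms of it and of $Z$. If $N$ is large, this still leaves at least a third of the members.

The inequality of arithmetic and geometric means gives $m_N\ge C_1^{-N}$. On the other hand, $\psi(o)=0$ and $\lambda$ is diffuse, so $m_N=O(2^{-\alpha N})$, that is,
\[
\sum_{j<N}\log_2(m_j/m_{j+1})\ge\alpha N-O(1).
\]
The indices with $m_j/m_{j+1}\le2^{\alpha/2}$ contribute at most $\alpha N/2$ to this sum. If there are $J$ other indices, they contribute at most $J\log_2(C_1N/J)$, by concavity. Hence $J\ge c_1N$.

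For each of these $J$ indices, the annulus $B(o,2^{1-j})\setminus B(o,2^{-j})$ has measure at least $(1-2^{-\alpha/2})m_j$. The part of it outside $Z$ is a fraction that tends to $0$ as $j$ grows. The part where $\psi<2^{-C_2N}$ has measure $O(2^{-\alpha C_2N})$, which is negligible compared with $C_1^{-N}$ if $C_2$ is large. So at least $c_1N/2$ of these annuli, all near $o$, contain a point of $Z\cap\supp\lambda$ with $\psi\ge2^{-C_2N}$. If $\dim L^\perp=1$, this already contradicts~\eqref{eq:flat}.

Otherwise, by~\eqref{eq:flat}, $|x|$ is within a constant factor of the distance to $o$ at these points. We can thus select $c_2N$ of them at which $x$ has the same sign and $|x|$ lies in distinct ranges $(2^{-j-1},2^{-j}]$, with $0\le j\le2N$. List them by decreasing $|x|$. Define the \emph{slope} of a point to be $\psi/|x|$. The slopes of the listed points lie between $2^{-C_2N}$ and a constant.

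Call a listed point \emph{bad} if it is the first, or if its slope is less than $1/\Lambda$ times the smallest earlier slope. Each bad point after the first lowers the running minimum by a factor $\Lambda$. Hence, for a large enough constant $\Lambda$, at most half of the listed points are bad. Averaging over $j$ and over the sign, we find one value of $j$ and one sign such that, with probability at least $c_3>0$, a member\footnote{The set of such members is analytic, and hence measurable.} has points $p\in Z\cap\supp\lambda$ and $p^+\in\supp\lambda$, both with this sign of $x$, such that
\begin{equation}\label{eq:pair}
|x(p)|\le2^{-j}<|x(p^+)|,\qquad \psi(p)>0,\qquad \mathrm{slope}(p^+)\le\Lambda\cdot\mathrm{slope}(p).
\end{equation}

\smallskip\noindent\textit{Comparing members.}
Fix such a pair $(p,p^+)$ for each of these members. Among the points $p$, choose one, $p^*$, whose slope is at least half their supremum. Let $(g,\lambda)$ be any of these members, and let $\bar p$ be the point of the segment from $o$ to its point $p^+$ with $x(\bar p)=x(p^*)$. Then $\bar p\in\K$ and $g(\bar p)=0$, and~\eqref{eq:pair} gives $\psi(\bar p)\le2\Lambda\psi(p^*)$. Consequently $|p^*-\bar p|=|w(p^*)-w(\bar p)|\le C_3|w(p^*)|$, and~\eqref{eq:basic} yields
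\[
0\le g(w(p^*))=g(p^*)\le C_3\theta\,|w(p^*)| .
\]
We have found a unit vector $v_\theta$, orthogonal to $L^\perp$, such that $|g(v_\theta)|\le C_3\theta$ with probability at least $c_3$. Let $\theta\to0$, and let $v$ be a limit point of the vectors $v_\theta$. Then $g(v)=0$ with probability at least $c_3$. But $\{g\in L\mid g(v)=0\}$ is a proper subspace of $L$, contradicting the definition of a piece. $\Box$

\begin{theorem}\label{thm:exact}
If $\dim V\le3t+2$, then in any contact system in $V$, the conditional law of $g$ given a $t$-sample is almost surely purely atomic.
\end{theorem}

\noindent{\bf Proof.}
We use induction on $t$. For $t=0$ we claim that $g$ takes at most two values. Otherwise there are members with distinct functionals $g_1,g_2,g_3$, and by (C1), (C2), and diffuseness there are points $v_1,v_2,v_3$ with $g_i(v_i)=0$ and $g_i(v_j)>0$ for $i\ne j$. The matrix $(g_i(v_j))$ then has positive determinant, which is impossible when $\dim V\le2$.

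Let $t\ge1$, and condition on $p_1=o$, with $o$ as in Lemma~\ref{lem:three}. A countable mixture of purely atomic laws is purely atomic, so it suffices to treat a single piece. If $\dim L\le1$, then $g$ is constant. Otherwise $\dim L\le3(t-1)+2$.

In the latter case, every member of the piece has $\lambda(L^\perp)=0$, because some functional of $L$ does not vanish identically on its support. Project $V$ orthogonally along $L^\perp$, and rescale the images to unit length. The functionals of the piece act on the target space, which has dimension $\dim L$, and (C1) and (C2) are preserved. The image measures are diffuse, since the rescaling can only increase $|h|$ for $h\in L$. We thus obtain a contact system to which the induction hypothesis applies. The images of $p_2,\ldots,p_t$ confine $g$ to a countable set almost surely, and hence so do the points themselves. $\Box$

\section{Enclosing Regular Measures in Few Convex Sets}
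\label{sec:enclose}

Let $\lambda$ be a compactly supported probability measure on $\reals^d$. We call it \emph{$\alpha$-regular} if, for every affine function $h$ and every $u>0$,
\begin{equation}\label{eq:reg}
\lambda\Bigl\{|h|<u\max_{\supp\lambda}|h|\Bigr\}\le(4du)^\alpha .
\end{equation}
This property is affinely invariant. Choosing $u$ so that the right-hand side is $1/2$ shows that
\begin{equation}\label{eq:mean}
\max_{\supp\lambda}|h|\le C_{d,\alpha}\int|h|\,d\lambda .
\end{equation}

In this section $\lambda$ is a random measure, and $T$ is a tuple of $k$ independent points drawn from it. A \emph{label} is a random variable with finitely many values that is conditionally independent of $T$ given $\lambda$. We write $H$ for entropy and $I$ for mutual information, and logarithms are to base $2$. A convex body $Y$ is \emph{round} if $B(0,1)\subseteq Y\subseteq B(0,d)$. By John's theorem, every convex body has a round affine image.

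\subsection{A single step}

Measures that hug the boundary of a body can be sorted into much smaller bodies, in such a way that $T$ nearly reveals where each measure goes.

\begin{lemma}\label{lem:step}
For all $\alpha,\beta>0$ there is an $\eta_0>0$ with the following property. Let $Y$ be round, and let $\lambda$ be a random $\alpha$-regular measure on $Y$ that takes finitely many values and whose barycenter is always within distance $\eta_0$ of $\bd Y$. Then there are a number $\rho\ge1/\beta$ and a label $W$ such that
\begin{itemize}
\item[(i)] $H(W\mid T)\le\beta\rho$, and
\item[(ii)] for each value of $W$, the supports of the measures that can receive it have a joint convex hull of volume at most $2^{-\rho}\vol Y$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
Suppose that $(Y_i,\lambda_i)$ are counterexamples for values of $\eta_0$ tending to $0$. After passing to a subsequence, $Y_i$ converges to a round body $Y$, and the law of $\lambda_i$ converges weakly. By Skorokhod's representation theorem, we may assume that $\lambda_i\to\lambda$ weakly, almost surely. The limit $\lambda$ is supported on $Y$ and has its barycenter on $\bd Y$. It is $\alpha$-regular, because the set in~\eqref{eq:reg} is open and $\max_{\supp\lambda}|h|\le\liminf_i\max_{\supp\lambda_i}|h|$.

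Let $\G$ be the compact convex set of affine functions $g$ with $g\ge0$ on $Y$ and $g(0)=1$. The functions in $\G$ that vanish at the barycenter of $\lambda$, or equivalently on $\supp\lambda$, form a nonempty compact convex set. Let $g_\lambda$ be its centroid, taken in its affine hull; this is a Borel function of $\lambda$. The centroid is a relative interior point, so $\Phi_\lambda=Y\cap\{g_\lambda=0\}$ is the smallest exposed face of $Y$ containing $\supp\lambda$, and it determines $g_\lambda$.

If $g_{\lambda'}$ vanishes on $\supp\lambda$, then $\Phi_\lambda\subseteq\Phi_{\lambda'}$. If these faces also have the same dimension, they coincide, and $g_{\lambda'}=g_\lambda$. Now map each $p\in\reals^d$ to the unit vector in the direction $(1,p)\in\reals^{d+1}$. Conditioned on any value of $\dim\Phi_\lambda$, the pairs $(g_\lambda,\lambda)$ become a contact system. Since $d+1\le3k+2$, Theorem~\ref{thm:exact} shows that the law of $g_\lambda$ given $T$ is almost surely purely atomic.

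Let $W^\eta$ be the cell containing $\nabla g_\lambda$ in the grid of side $\eta$. There are $O(\eta^{-d})$ relevant cells. For a purely atomic law, all but an arbitrarily small part of the mass lies on finitely many atoms, so the entropy of the cell is $o(\log(1/\eta))$. By dominated convergence, $H(W^\eta\mid T)=o(\log(1/\eta))$ as $\eta\to0$. Put $\rho=\log(1/(C\eta))$, for a constant $C=C(d)$ specified below, and fix $\eta$ so small that $\rho\ge1/\beta$ and $H(W^\eta\mid T)<\beta\rho$.

We define a label $W_i$ for $\lambda_i$. If $|g_\lambda|\le\eta$ on $\supp\lambda_i$, put $W_i=W^\eta$. By~\eqref{eq:mean}, the probability of this event tends to $1$. Otherwise, choose an affine function $g\ge0$ on $Y_i$, with $g(0)=1$, that is smallest at the barycenter of $\lambda_i$, and let $W_i$ be the cell of its gradient. For large $i$, \eqref{eq:mean} shows that $g\le\eta$ on $\supp\lambda_i$. In both cases, if $a$ is the center of the cell $W_i$, then $|1+\langle a,p\rangle|=O(\eta)$ on $\supp\lambda_i$, and in particular $|a|\ge1/(2d)$. Thus all supports with the same label lie in a common slab of width $O(\eta)$, which gives (ii) for a suitable $C$.

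Finally, let $T_i$ be drawn from $\lambda_i$. The pair $(W_i,T_i)$ converges in distribution to $(W^\eta,T)$. Hence $H(W_i)\to H(W^\eta)$, and since mutual information is lower semicontinuous under weak convergence~\cite{PW}, we have $\limsup_i H(W_i\mid T_i)\le H(W^\eta\mid T)<\beta\rho$. So (i) also holds for large $i$, a contradiction. $\Box$

\subsection{Iterating the step}

\begin{lemma}\label{lem:few}
For every $\beta>0$ there is a constant $C$ such that the following holds for all sufficiently small $\delta$. Let $\mu$ be a probability measure on $[-2,2]^d$ with density at most $\delta^{-d}$. Let $S$ be a random set, taking finitely many values, that always satisfies $\mu(S)\ge m$, where $m\ge\delta^{2d}$. Then there is a family of at most $m^{-k}\delta^{-\beta}$ convex sets such that, with probability at least $\delta^\beta$, some $Y$ in the family satisfies
\begin{itemize}
\item[(i)] $\mu(S\cap Y)\ge\delta^\beta\mu(S)$, and
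\item[(ii)] $\sup_Y h\le C\sup_S h$ for every affine function $h$ that is nonnegative on $\supp\mu$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
Let $\alpha,\beta'\le1/2$ be sufficiently small in terms of $\beta$ and $d$, and let $\eta_0$ be given by Lemma~\ref{lem:step} for $\alpha$ and $\beta'$.

\smallskip\noindent\textit{Extracting a regular measure.}
For each value of $S$, choose a convex body $X\subseteq[-2,2]^d$ that maximizes $\mu(S\cap X)/(\vol X)^\alpha$. A maximizer exists, since the ratio is continuous and tends to $0$ with $\vol X$. Let $\lambda$ be $\mu$ conditioned on $S\cap X$.

For an affine $h$, the set $X\cap\{|h|<u\max_X|h|\}$ has volume at most $4du\vol X$. Indeed, if it is nonempty and $u\le1/2$, then it lies in a slab whose width is at most $4u$ times the width of $X$ in the same direction, and every section of $X$ has area at most $d\vol X$ divided by the latter width. The maximality of $X$ now implies that $\lambda$ is $\alpha$-regular.

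Comparing $X$ with the whole cube gives
\[
\delta^{-d}\vol X\ \ge\ \mu(S\cap X)\ \ge\ \mu(S)\,(4^{-d}\vol X)^\alpha .
\]
It follows that $\vol X\ge\delta^{7d}$, and then that $\mu(S\cap X)\ge\delta^{8d\alpha}\mu(S)$. By the density bound, every convex set containing $\supp\lambda$ has volume at least $\delta^{7d}$.

\smallskip\noindent\textit{Labelling.}
We assign to $\lambda$ a string of labels, in stages. Given the string produced so far, let $Y$ be the joint convex hull of the supports of all measures compatible with it, and apply an affine map that makes $Y$ round. Append a bit indicating whether the barycenter of $\lambda$ is farther than $\eta_0$ from $\bd Y$. If it is, stop. If it is not, apply Lemma~\ref{lem:step} to the conditional distribution of $\lambda$ given the string, append $W$, and continue. Conditioned on the string and on $\lambda$, the tuple $T$ still consists of independent points from $\lambda$, so the lemma applies.

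A stage with parameter $\rho$ divides the volume of $Y$, in the original coordinates, by at least $2^\rho$. Hence the process stops, and the parameters $\rho$ along any string sum to at most $8d\log(1/\delta)$. Given $T$ and the preceding string, the label $W$ and the next bit together have entropy at most $\beta'\rho+1\le2\beta'\rho$. By the chain rule, the final string $\omega$ satisfies
\[
H(\omega\mid T)\le1+16d\beta'\log(1/\delta).
\]
Moreover, $I(\lambda;T)$ is at most the expected relative entropy of $\lambda^k$ with respect to any fixed measure. Taking this measure to be $\mu^k$, we get
\[
I(\omega;T)\le I(\lambda;T)\le k\,{\bf E}\log\frac1{\mu(S\cap X)}\le k\log\frac1m+8dk\alpha\log\frac1\delta .
\]
Adding the two bounds, we obtain $H(\omega)\le k\log(1/m)+(\beta/2)\log(1/\delta)$.

Call a final string \emph{popular} if its probability is at least $m^k\delta^\beta$. There are at most $m^{-k}\delta^{-\beta}$ popular strings. By Markov's inequality, applied to $\log(1/\Pr[\omega])$, the string $\omega$ is popular with probability at least $\beta/(4dk+2\beta)\ge\delta^\beta$.

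Our family consists of the bodies $Y$ at which the popular strings stop. Property (i) holds because $\supp\lambda\subseteq Y$. For (ii), note that $h\ge0$ on $Y$, and that in the round position $Y$ contains the ball of radius $\eta_0$ about the barycenter $b$ of $\lambda$. Hence $|\nabla h|\le h(b)/\eta_0$ in this position, and $\sup_Yh\le(1+2d/\eta_0)h(b)\le C\sup_Sh$. $\Box$

\section{Covering the Caps of a Point Set}
\label{sec:cover}

Let $P$ be a set of $n$ points in $[-1,1]^d$, let $0<\eps\le1$, and let $\delta$ be sufficiently small in terms of $d$ and $\eps$. We use Lemma~\ref{lem:few} to cover all the $\delta$-caps of $P$.

\paragraph{Discretization.}
By a \emph{cube} we mean a half-open cell of the grid of side $\delta$ that meets $P$. There are $M=O(\delta^{-d})$ cubes. Let $\mu$ be the probability measure that is uniform on each cube $\tau$ and gives it mass $\frac12(|P\cap\tau|/n+1/M)$. Its density is at most $\delta^{-d}$, and every cube has mass at least $\delta^{2d}$.

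Let $\HH$ be a set of $O(\delta^{-d})$ affine functions whose gradients form a $\delta$-net in the unit ball, each shifted so that its minimum on $\supp\mu$ is $0$. If $f$ is linear and $|\nabla f|\le1$, then some $h\in\HH$ has $|\nabla h-\nabla f|\le\delta$, and therefore
\begin{equation}\label{eq:net}
\bigl|(f-\min\nolimits_Pf)-h\bigr|\le5\sqrt d\,\delta\qquad\text{on }\supp\mu .
\end{equation}
Call a pair $(h,\tau)$ a \emph{contact} if $h\le6d\delta$ at some point of the cube $\tau$. The cubes in contact with $h$ cover the $\delta$-cap of $f$, and on all other cubes $f>\min_Pf$.

\paragraph{One round.}
Let $F$ be any nonempty set of contacts. We claim that there is a family of sets $S$, each a union of cubes, with $\sum\mu(S)^k\le\delta^{-\eps/3}$, and an assignment of at most one set $S(h)$ of the family to each $h\in\HH$, such that $h=O(\delta)$ on $S(h)$, and $\tau\subseteq S(h)$ for at least $\delta^{\eps/2}|F|$ of the contacts $(h,\tau)\in F$.

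One application of Lemma~\ref{lem:few} is not enough, since the sets that it produces may be much heavier than the sets it is applied to. We therefore apply it repeatedly, until the weight stops growing. Put $\gamma=\eps/(4k)$ and $\beta=\gamma\eps/(20d)$.

We maintain a set of surviving contacts and a partition of their functions into \emph{groups}, initially singletons. To \emph{balance} the groups, we proceed as follows. For a group $\Gamma$ and a cube $\tau$, consider the number of surviving contacts $(h,\tau)$ with $h\in\Gamma$, divided by $\mu(\tau)$. The nonzero ratios fall into $O(\log(1/\delta))$ dyadic classes. For each group, keep the class with the most contacts, and let $S_\Gamma$ be the union of its cubes. Then keep only the groups with $m\le\mu(S_\Gamma)<2m$, for the best dyadic value of $m\in[\delta^{2d},1]$. Balancing retains a fraction $\Omega(1/\log^2(1/\delta))$ of the contacts. We keep the invariant that every $h\in\Gamma$ is $O(\delta)$ on $S_\Gamma$. It holds after the initial balancing, by the definition of a contact.

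In a \emph{step}, we draw a group $\Gamma$ with probability proportional to its number of contacts, and apply Lemma~\ref{lem:few} to the random set $S_\Gamma$. Each group for which the lemma provides a set $Y$ is assigned to one such set, and keeps only the contacts whose cubes meet $Y$. By (i) and the balance, these are at least a fraction $\delta^\beta/2$ of its contacts. The other groups are discarded. We merge all groups assigned to the same $Y$, and balance again, obtaining a new value $m'$. By (ii), every function of a merged group is $O(\delta)$ on $Y$, and hence on all cubes that meet $Y$. So the invariant is preserved, with a larger constant. The step retains at least a fraction $\delta^{3\beta}$ of the contacts, and leaves at most $m^{-k}\delta^{-\beta}$ groups.

If $m'>\delta^{-\gamma}m$, we perform another step; this can happen at most $2d/\gamma$ times. Otherwise we stop, and then
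\[
\sum_\Gamma\mu(S_\Gamma)^k\le m^{-k}\delta^{-\beta}(2m')^k\le2^k\delta^{-\beta-k\gamma}\le\delta^{-\eps/3}.
\]
The fraction of contacts that survive is at least $\delta^{3\beta(2d/\gamma+2)}\ge\delta^{\eps/2}$. The number of steps is bounded independently of $\delta$, and thus so is the constant in the invariant. Assigning $S_\Gamma$ to each $h\in\Gamma$ proves the claim.

\paragraph{Covering all contacts.}
We apply the claim repeatedly to the contacts not yet covered. There are $O(\delta^{-2d})$ contacts, so $O(\delta^{-\eps/2}\log(1/\delta))$ rounds cover all of them, and each $h$ receives at most one set per round. Replace each set $S$ by $A=P\cap S$, and note that $|A|\le2n\mu(S)$. In view of~\eqref{eq:net}, this proves our main combinatorial result.

\begin{theorem}\label{thm:cover}
For every $d\ge2$ and $\eps>0$ there is a constant $C$ such that the following holds for all sufficiently small $\delta$, with $k=\lfloor(d+1)/3\rfloor$. Every set $P$ of $n$ points in $[-1,1]^d$ has a family $\A$ of subsets with
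\[
\sum_{A\in\A}|A|^k\le\delta^{-\eps}n^k
\]
such that, for every linear function $f$ with $|\nabla f|\le1$, the $\delta$-cap of $f$ is covered by at most $\delta^{-\eps}$ sets of $\A$, each contained in the $C\delta$-cap of $f$.
\end{theorem}

The sets of $\A$ are determined by unions of cubes, and the sets used for $f$ depend only on a nearby function $h\in\HH$. Once the number of points in each cube is known, a suitable family and assignment can therefore be found by exhaustive search, in time that depends only on $d$ and $\delta$.

\section{Extreme-Point and Nearest-Neighbor Searching}
\label{sec:ds}

Let $P$ be an arbitrary set of $n$ points in $\reals^d$, and let $0<\xi<1$. The \emph{range} of a linear function $f$ on a set $A$ is $\max_Af-\min_Af$. We seek a point $p\in P$ for which $f(p)-\min_Pf$ is at most $\xi$ times the range of $f$ on $P$. Fix $\eps>0$ and a sufficiently small constant $\delta$.

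\paragraph{Overall data structure.}
We build a tree of depth $D=\lceil2\log(1/\xi)/\log(1/\delta)\rceil$. Each node is associated with a nonempty subset $A\subseteq P$ and stores one of its points. The root is associated with $P$.

At a node of depth less than $D$, choose any $v_0\in A$, and repeatedly choose $v_i\in A$ farthest from the affine hull of $v_0,\ldots,v_{i-1}$, until this hull contains $A$. With origin $v_0$ and basis vectors $v_i-v_0$, all coordinates of the points of $A$ are at most $2^d$ in absolute value. Scale them by $2^{-d}$, pad with zeros if necessary, and apply Theorem~\ref{thm:cover}. The node stores this coordinate system, has one child for each set of $\A$, and records which children serve each $h\in\HH$.

The work at the node is $O(|A|)$. The sum of $|A|^k$ over the nodes at depth $j$ is at most $\delta^{-\eps j}n^k$. Since $k\ge1$, the total storage and preprocessing time are $O(\delta^{-\eps D}n^k)=O(\xi^{-2\eps}n^k)$.

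\paragraph{Query procedure.}
At a node, we restrict $f$ to the affine hull of $A$ and express it in the local coordinates. If it is constant, we go no deeper. Otherwise we scale it so that its gradient has $\ell_1$-norm $1$, find a nearby $h\in\HH$ in constant time, and visit the children that serve $h$. We return the best point stored at a visited node.

After the scaling, the range of $f$ on $A$ is at least $2^{-d}/d$, as witnessed by the points $v_i$, whereas its range on each visited child is at most $C\delta$. So the range shrinks by a factor of at least $\delta^{-1/2}$ per level. A minimizer of $f$ on $P$ lies in the $\delta$-cap of every set containing it, and is therefore passed on to some visited child. It ends in a visited node on which the range of $f$ is at most $\xi$ times its range on $P$, so the answer is correct. The query visits $O(\delta^{-\eps D})=O(\xi^{-2\eps})$ nodes.

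If the coordinates of $P$ and the coefficients of $f$ are integers of absolute value at most $U$, then the range of $f$ on $P$ is at most $2dU^2$. Choosing $\xi=1/(3dU^2)$ then forces the answer to be exact. Each coordinate system is defined by at most $d+1$ input points, so all computations involve rational numbers with $O(\log U)$ bits. Rescaling $\eps$, we arrive at the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $k=\lfloor(d+1)/3\rfloor$, and $\eps>0$, and let $P$ be a set of $n$ points in $\reals^d$.

\noindent(a) For any $0<\xi<1$, there is a data structure of size $O(n^k\xi^{-\eps})$, constructible deterministically within the same time bound, that answers extreme-point queries with relative error $\xi$ in $O(\xi^{-\eps})$ time.

\noindent(b) If points and queries have integer coordinates of absolute value at most $U$, then exact extreme-point queries can be answered in $O(U^\eps)$ time, with $O(n^kU^\eps)$ storage and preprocessing time.
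\end{theorem}

\paragraph{Nearest neighbors of points and lines.}
For a query point $q\in\reals^d$, the quantity $|p-q|^2-|q|^2$ is a linear function of $(p,|p|^2)\in\reals^{d+1}$. For a query line $\ell$ in $\reals^3$ through the points $a$ and $b$, we have
\[
|b-a|^2\cdot\mathrm{dist}^2(p,\ell)=|(p-a)\times(b-a)|^2 .
\]
The right-hand side is a quadratic polynomial in $p$. Up to an additive constant, it is thus a linear function of the nine monomials of degrees $1$ and $2$ in the coordinates of $p$. In both cases, polynomially bounded integers are mapped to polynomially bounded integers. Applying Theorem~\ref{thm:main}(b) in dimensions $d+1$ and $9$, respectively, gives:

\begin{corollary}\label{cor:nn}
Let $P$ be a set of $n$ points, and assume that all input and query coordinates are integers bounded by $n^{O(1)}$.

\noindent(a) In $\reals^d$, the point of $P$ nearest to, or farthest from, a query point can be found in $O^*(1)$ time, with $O^*(n^{\lfloor(d+2)/3\rfloor})$ storage and preprocessing time.

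\noindent(b) In $\reals^3$, the point of $P$ nearest to, or farthest from, the line through two query points can be found in $O^*(1)$ time, with $O^*(n^3)$ storage and preprocessing time.
\end{corollary}

\section{A Matching Lower Bound}
\label{sec:lower}

Let $P\subset\ints^d$, and fix a constant $c$. A \emph{certificate system} of size $s$ and cost $Q$ is a family of $s$ convex polyhedra, each defined by at most $c$ closed linear inequalities, with the following property: for every query $f$, the set $P$ is covered by at most $Q$ polyhedra of the family on each of which $f\ge\min_Pf$. This is a variant of the polyhedral covers in~\cite{Er}. It does not charge for finding the polyhedra.

The structure of Theorem~\ref{thm:main}(b) yields a certificate system of size $O(n^kU^\eps)$ and cost $O(U^\eps)$. Indeed, at a visited node, the points not passed on to visited children lie in cubes that are not in contact with $h$. The closures of these $O(1)$ cubes, intersected with the affine hull of $A$, are polyhedra on which $f\ge\min_Pf$. At a node where the search ends, $f$ is constant on the affine hull of $A$, and this hull itself serves as the polyhedron.

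We now show that the exponent cannot be lowered. For $k=1$, a linear lower bound follows by taking $n$ points on a parabola, with the tangents as queries: each point must then be a vertex of some polyhedron of the system. So let $k\ge2$, and put $t=kQ$ and $B=\lfloor n/(kt^k)\rfloor$. We may assume that $B\ge1$, as the bound below is trivial otherwise. Let $P$ be the image of the grid $\{1,\ldots,t\}\times\{1,\ldots,\lfloor n/t\rfloor\}$ under the map
\[
(x,y)\ \mapsto\ \bigl(y^2,\ y,\ xy,\ \ldots,\ x^{k-1}y,\ x,\ x^2,\ \ldots,\ x^{2k-2}\bigr)\in\ints^{3k-1}.
\]
Since $3k-1\le d$, we may regard $P$ as a subset of $\ints^d$.

Let $\varphi$ be one of the $B^k$ polynomials of degree $k-1$ with coefficients in $\{1,\ldots,B\}$. Its graph contains exactly $t$ grid points. The expression $(y-\varphi(x))^2-\varphi(0)^2$ is a linear function $f_\varphi$ of the lifted point, and it attains its minimum on $P$ precisely at these $t$ points. All coordinates and coefficients involved are integers of absolute value at most $n^2$.

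Among the at most $Q$ polyhedra that certify $f_\varphi$, one, say $\Pi$, contains at least $k$ of the $t$ minimizers. The set $\Pi\cap\{f_\varphi=\min_Pf_\varphi\}$ is a face of $\Pi$, possibly $\Pi$ itself. The points of $P$ in this face all come from the graph of $\varphi$, and there are at least $k$ of them, so the face determines $\varphi$. As each polyhedron has at most $2^c$ nonempty faces, $s\ge B^k/2^c$. This establishes:

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and $k=\lfloor(d+1)/3\rfloor$. For all $n$ and $Q$ there is a set of at most $n$ points in $\ints^d$, with coordinates at most $n^2$ in absolute value, for which every certificate system of cost $Q$ has size $\Omega(n^k/Q^{k^2})$. This holds even if queries are restricted to integer coefficients of absolute value at most $n^2$.
\end{theorem}

\section{Conclusion}

We have shown that the size of the convex hull does not determine the storage needed for fast extreme-point searching. For polynomially bounded integer input, the exponent is $\lfloor(d+1)/3\rfloor$, with a matching lower bound for structures based on polyhedral certificates. Through linearization, this lowers the storage for nearest-neighbor queries with points in all sufficiently high dimensions, and for queries with lines in $\reals^3$.

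Several questions remain.
\begin{itemize}
\item Can the dependence on the precision be removed? We use it twice in Lemma~\ref{lem:few}: to extract a regular measure of substantial mass, and to bound the total decrease in volume.
\item Can the query time be made polylogarithmic with the same storage? Our compactness argument gives no explicit dependence on $\eps$.
\item Corollary~\ref{cor:nn}(b) treats a cylinder as an arbitrary quadric. Does the special geometry of cylinders allow $O^*(n^2)$ storage for line queries in $\reals^3$?
\end{itemize}

\end{document}
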